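\documentclass[11pt,fleqn]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\para}[1]{\paragraph{#1}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\GAME}{\mathrm{GAME}}
\newcommand{\CP}{\mathrm{CP}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\vx}{\bar x}
\newcommand{\vy}{\bar y}

\title{\bf CNF Instances That Need Large Coefficients\\ in Cutting Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cutting planes refutations never need coefficients of more than exponential magnitude, and it has been asked since the 1990s whether polynomial magnitude is already enough. De Rezende, Meir, Nordstr\"om, Pitassi, Robere and Vinyals (FOCS 2020) separated the two versions of the system when length and space are bounded simultaneously. For length alone, no superpolynomial separation was known.

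We give an exponential separation. We construct $3$-CNF formulas of size $\poly(n)$ that have cutting planes refutations of size $\poly(n)$ with $O(n\log n)$-bit coefficients, but need length $2^{n/5}$ when the coefficients have at most $n/4$ bits. The formulas say that both players win an acyclic game whose weights are written in binary. The same game separates monotone real circuits from monotone Boolean circuits exponentially on an explicit function. We also show that OBDD refutations do not simulate cutting planes, whatever the variable order.

The argument resembles the rank-based interpolation scheme that Hakoniemi, Limaye and Tzameret (2026) used for the Ideal Proof System. We cut each line along a partition of the variables and build a monotone interpolant from the low-dimensional space found at the cut. The new ingredient is a monotone function for which this dimension has to be exponential.
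\end{abstract}

\section{Introduction}

This work concerns the size of the numbers in cutting planes proofs. Cutting planes ($\CP$) refutes a CNF formula by writing its clauses as linear inequalities and deriving $0\ge1$ by addition and rounding \cite{Chv73,CCT87}. Every refutation can be rewritten, with polynomial overhead, so that its coefficients have polynomially many \emph{bits} \cite{CCT87,BC96}. The subsystem $\CP^*$ asks for coefficients of polynomial \emph{magnitude}.

Whether $\CP^*$ polynomially simulates $\CP$ is a question from the 1990s \cite{BC96,BPR97}; see \cite{dRMN20,dRGR22} for background. One difficulty is that the standard hard formulas for $\CP^*$ are hard for $\CP$ as well. We answer the question in the negative. To describe the proof we first recall three notions.

\para{Branching programs and the cut.}
A read-once oblivious algebraic branching program (roABP) reads its variables once, in a fixed order. Suppose it has width $r$ and reads $\vx$ before $\vy$. Cutting it after the last $\vx$-variable writes its output as $\sum_{i\le r}f_i(\vx)g_i(\vy)$. Hakoniemi, Limaye and Tzameret \cite{HLT26} used this decomposition to prove lower bounds for CNF formulas in the Ideal Proof System over roABPs. It applies to cutting planes too, because an inequality with small coefficients is computed by a narrow program that keeps a running sum. With large coefficients, the dimension at the cut can be exponential.

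\para{Feasible interpolation.}
Suppose one half of a formula says that an input is accepted by a monotone function, and the other half says that a larger input is rejected. Monotone feasible interpolation turns a refutation of this formula into a monotone device that computes the function. For $\CP^*$ the device is a monotone Boolean circuit \cite{BPR97,Kra97}. For $\CP$ it is a monotone real circuit \cite{Pud97}.

\para{Monotone real circuits.}
The gates of a monotone real circuit are arbitrary nondecreasing functions of two real arguments. Rosenbloom \cite{Ros97} showed by counting that such circuits can be exponentially smaller than Boolean ones. The counting argument gives no explicit function, and the usual lower-bound methods for monotone circuits extend to real gates \cite{Pud97,HC99,GGKS20}. Separating $\CP$ from $\CP^*$ by interpolation requires a method that does not extend.

\subsection{Our Results}

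Throughout, $n$ is a sufficiently large integer.

\begin{theorem}[Main separation; see Theorems~\ref{thm:fixed} and~\ref{thm:upper}]\label{thm:main}
There are explicit $3$-CNF formulas $\varphi_n$ of size $\poly(n)$ with the following properties.
\begin{enumerate}
\item $\varphi_n$ has a cutting planes refutation of length $\poly(n)$ whose coefficients have $O(n\log n)$ bits.
\item Every cutting planes refutation of $\varphi_n$ with coefficients of absolute value at most $2^{n/4}$ has length at least $2^{n/5}$.
\end{enumerate}
\end{theorem}

The upper bound uses the ordinary syntactic rules. The lower bound allows every sound inference from two premises. The two bounds on the bit length differ only by a logarithmic factor.

The lower bounds are obtained in three steps, arranged as in \cite{HLT26}:
\begin{enumerate}
\item interpolation at a fixed cut;
\item a hard monotone function;
\item lifting to all variable orders.
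\end{enumerate}
The first two steps suffice for Theorem~\ref{thm:main}.

\para{Interpolation.}
If an inequality has rank $r$ across the cut, then fixing $\vx$ leaves one of at most $r+1$ conditions on $\vy$. A refutation with $S$ such lines gives a monotone Boolean circuit with $O(Sr^3)$ gates (Section~\ref{sec:interpolation}).

\para{Hard monotone function.}
Two players, Max and Min, move a token through a fixed acyclic graph, and Min pays Max the total weight of the edges used. The function $\GAME_n$ receives the bits of the weights and tells whether the value of the game reaches a fixed threshold.

\begin{theorem}[Real versus Boolean gates; see Theorem~\ref{thm:circuit}]\label{thm:introcircuit}
The monotone function $\GAME_n$ has $\poly(n)$ inputs and is computable in polynomial time. It has monotone real circuits of size $\poly(n)$, and it requires monotone Boolean circuits of size more than $2^{n-1}$.
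\end{theorem}

\noindent\textit{Proof idea:} On our hard inputs each player labels the positions with long numbers, $A$ for Max and $B$ for Min. Unless the two inputs visibly conflict, the difference $B-A$ is zero at the start, is preserved along the play, and is positive at the end. A real gate can carry the comparison of $A$ with $B$ through the game.

A Boolean gate only defines a rectangle of input pairs, and a large rectangle that contains many pairs with $B=A$ also contains pairs with $B>A$. Moreover, a large rectangle can record only a short part of the play. Once it has lost the link between a position and the start, we can raise the difference at that position from zero to a positive value without leaving the rectangle. In this way we descend from the output gate to an input gate without ever exposing a conflict, which is impossible.

\para{Lifting.}
Ordered binary decision diagrams (OBDDs) form a refutation system that simulates $\CP^*$ \cite{AKV04}. The first two steps show that $\varphi_n$ is hard for it in orders that read $\vx$ before $\vy$. Selector variables remove the dependence on the order, and we choose them so that the short $\CP$ refutation survives.

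\begin{theorem}[All variable orders; see Theorems~\ref{thm:allorders} and~\ref{thm:upperlift}]\label{thm:introobdd}
There are explicit CNF formulas $\Psi_n$ of size $\poly(n)$ that have cutting planes refutations of size $\poly(n)$, and that require OBDD refutations of size at least $2^{n/5}$ in every variable order.
\end{theorem}

\subsection{Connection to Previous Work}

The closest result we know is that of de Rezende, Meir, Nordstr\"om, Pitassi, Robere and Vinyals \cite{dRMN20}. They found formulas that $\CP$ refutes in polynomial length and constant line space, while $\CP^*$ cannot achieve subexponential length and subpolynomial line space together. They also separated monotone real \emph{formulas} from monotone Boolean formulas explicitly. Theorem~\ref{thm:main} removes the bound on space, and Theorem~\ref{thm:introcircuit} passes from formulas to circuits. A single threshold gate cannot give the latter separation, since it has polynomial-size monotone circuits \cite{BW06}, although it can be hard in constant depth \cite{COS17}.

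From \cite{HLT26}, which builds on Pudl\'ak and Sgall \cite{PS96}, we take the idea of lifting to all variable orders. They too charge a proof for its dimension at one cut. Their refutations are static and yield span programs. Ours are dag-like, so the interpolant is a circuit. In that form the interpolation step is essentially due to Bonet, Pitassi and Raz \cite{BPR97} and Kraj\'\i\v{c}ek \cite{Kra97,Kra08}, and we include its short proof.

The circuit lower bound discards a few inputs at each gate, as in the lifting theorem of Garg, G\"o\"os, Kamath and Sokolov \cite{GGKS20}. Lemma~\ref{lem:partition} is the density-restoring partition of \cite{GPW20}. The probabilistic part of Lemma~\ref{lem:extension} is a large-alphabet version of the spreadness argument of Lovett, Meka, Mertz, Pitassi and Zhang \cite{LMM22}. The pointer structure of our inputs is suggested by the coloured local search principle \cite{KST07,Tha16}, and formulas saying that both players win a game were studied by Atserias and Maneva \cite{AM11}. The new elements are the hard inputs, which hide a long number as a difference between the two sides, and the shifting argument of Lemmas~\ref{lem:shift} and~\ref{lem:clean}.

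Finally, the selectors in Section~\ref{sec:orders} range over a pairwise independent family of permutations, following Segerlind \cite{Seg08}; see also \cite{BIKS18}.

\subsection{Concluding Discussion and Open Problems}

The cost of a Boolean gate in our argument is a set of inputs of density about $2^{-n}$. A real gate stands for one Boolean gate per threshold value, and on our inputs it takes $2^{\Theta(n\log n)}$ values. This is why the argument fails for real gates, as it must.

We have not optimised the polynomials. In terms of the formula size $N$, the lower bounds are $2^{N^{\varepsilon}}$ for a small constant $\varepsilon>0$. We leave open whether the separation can be made strongly exponential, and whether the logarithmic gap between the two bit lengths in Theorem~\ref{thm:main} can be closed.

\section{Preliminaries}

\subsection{Notation}

Logarithms are binary, and $[k]=\{1,\dots,k\}$. The \emph{density} of a subset of a finite set is its probability under the uniform distribution. Bit $c$ of a nonnegative integer $U$ is written $U(c)$, with $U(0)$ least significant. A \emph{binary number} in a formula is a linear form $U=\sum_c2^cU(c)$ whose bits are variables or constants.

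\subsection{Cutting Planes and Semantic Refutations}

Lines of $\CP$ are linear inequalities with integer coefficients. A clause is written as ``the sum of its literals is at least $1$'', where $\neg w$ stands for $1-w$. The Boolean axioms are $w\ge0$ and $-w\ge-1$. There are two rules. We may add nonnegative integer multiples of two lines. From $\sum_i dc_iw_i\ge t$, with $d$ a positive integer, we may infer $\sum_ic_iw_i\ge\lceil t/d\rceil$.

A refutation derives $0\ge1$. Its \emph{length} is the number of lines, and its \emph{size} is the number of bits. We use Chv\'atal's completeness theorem \cite{Chv73}: from a system that includes the Boolean axioms, $\CP$ derives every integer inequality that holds on all $0$-$1$ solutions of the system.

A \emph{semantic refutation} of a CNF formula is a sequence of Boolean functions, called lines, that ends with the constant $0$. Each line is a clause of the formula or is implied by at most two earlier lines. Every $\CP$ refutation is a semantic refutation. An \emph{OBDD refutation} is a semantic refutation whose lines are OBDDs in one common variable order, and its size is the total number of nodes. This includes the system with conjunction and weakening of \cite{AKV04}.

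\subsection{Width at a Cut}

Let $L(\vx,\vy)$ be a Boolean function. Its \emph{subfunctions} are the functions $L(\xi,\cdot)$, where $\xi$ ranges over assignments to $\vx$. The \emph{cut width} of $L$ is the number of distinct subfunctions. The \emph{rank} of $L$ over a field is the dimension of their span. An OBDD that reads $\vx$ before $\vy$ has a node for each subfunction, so its size bounds the cut width.

An roABP of width $r$ computes an entry of a product of $r\times r$ matrices, one for each variable in the given order, whose entries are univariate polynomials in that variable. If it reads $\vx$ before $\vy$ and agrees with $L$ on Boolean inputs, then splitting the product shows that $L$ has rank at most $r$.

\subsection{Monotone Circuits}

A monotone Boolean circuit has variables, constants, and AND and OR gates of fan-in two. A monotone real circuit may use any nondecreasing function of at most two real arguments as a gate. In both cases the size counts all gates, including inputs.

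\section{Feasible Interpolation Property for a Fixed Cut}\label{sec:interpolation}

For linear inequalities, low rank already forces small cut width.

\begin{lemma}[Rank lemma]\label{lem:rank}
A linear inequality of rank $r$ over some field has cut width at most $r+1$. In particular, an integer inequality in $\nu$ variables with coefficients of absolute value at most $C$ has cut width at most $\nu C+2$.
\end{lemma}

\begin{proof}
Fixing $\vx$ changes only the constant term. So the subfunctions are indicators of nested sets. Indicators of distinct nonempty nested sets are linearly independent over every field, which proves the first claim. For the second, all partial sums lie in an interval of at most $\nu C+1$ integers. An roABP of that width keeps the partial sum and computes the inequality.
\end{proof}

We consider formulas of the form
\begin{equation}\label{eq:split}
\varphi=\varphi^{+}(\vx)\wedge\varphi^{-}(\vy)\wedge\bigwedge_i(\neg a_i\vee b_i),
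\end{equation}
where $\vx$ and $\vy$ are disjoint, the $a_i$ belong to $\vx$, and the $b_i$ belong to $\vy$. We write $a(\xi)$ and $b(\zeta)$ for the corresponding parts of assignments $\xi$ to $\vx$ and $\zeta$ to $\vy$.

\begin{theorem}[Feasible interpolation]\label{thm:interpolation}
Suppose that $\varphi^+$ is satisfiable and that \eqref{eq:split} has a semantic refutation with $S$ lines, each of cut width at most $W$. Then some monotone Boolean circuit of size at most $2SW^3$ outputs $1$ on $a(\xi)$ for all $\xi\models\varphi^+$, and outputs $0$ on $b(\zeta)$ for all $\zeta\models\varphi^-$.
\end{theorem}

\begin{proof}
Consider only assignments $\xi\models\varphi^+$ and $\zeta\models\varphi^-$. For every line $L$ and every subfunction $f=L(\xi,\cdot)$ we build a gate $g_{L,f}$ such that
\begin{enumerate}
\item $g_{L,f}(a(\xi))=1$ whenever $L(\xi,\cdot)=f$;
\item $g_{L,f}(b(\zeta))=0$ whenever $f(\zeta)=0$.
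\end{enumerate}
If $L$ is a tautology or a clause of $\varphi^+$ or $\varphi^-$, take the constant $1$. If $L$ is $\neg a_i\vee b_i$, take the constant $1$ for the subfunction $1$, and the $i$-th input for the subfunction $b_i$.

Now let $L$ follow from $L'$ and $L''$, which may coincide. Put
\[
g_{L,f}=\bigvee_{(f',f'')}\bigl(g_{L',f'}\wedge g_{L'',f''}\bigr),
\]
where $(f',f'')$ ranges over the pairs $(L'(\xi,\cdot),L''(\xi,\cdot))$ with $L(\xi,\cdot)=f$. The first property is immediate. If $f(\zeta)=0$, then by soundness each such pair has $f'(\zeta)=0$ or $f''(\zeta)=0$, which gives the second.

Each pair $(L,f)$ costs at most $2W^2$ gates. The last line has the single subfunction $0$, and its gate is the required output.
\end{proof}

\section{The Hard Monotone Function}

Fix the parameters
\[
h=n+2,\qquad q=10n\lceil\log n\rceil,\qquad m=n^5,\qquad M=2^{q-1}.
\]

\subsection{The Game}

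Let $V$ be a set of \emph{sites}, arranged in $h$ layers. Each layer has $q$ sites, numbered $0,\dots,q-1$. One site $o$ of the first layer is the \emph{origin}. The sites of the last layer are \emph{final}.

The game has the following positions and moves.
\begin{itemize}
\item At the start position $p_0$, Max moves to $(o,j)$ for some $j\in[m]$.
\item At $(u,j)$ with $u$ not final, Min moves to $(u,j,v)$ for some site $v$ of the next layer. Max then moves to $(v,j')$ for some $j'\in[m]$.
\item At $(u,j)$ with $u$ final, Min moves to a terminal position $(u,j,c)$ with $0\le c<q$.
\end{itemize}
A play from $p_0$ has $2h$ moves. Each move $e$ has a weight $0\le\omega_e<2^{q+1}$. Terminal positions have value $0$. Any other position $p$ has as its value $\val(p)$ the maximum or minimum, according to who moves, of $\omega_e+\val(p')$ over the moves $e=(p,p')$.

\begin{definition}
The input of $\GAME_n$ consists of the bits of all weights. The output is $1$ if and only if $\val(p_0)\ge\theta$, where $\theta=h2^q$.
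\end{definition}

This definition is a monotone real circuit of size $\poly(n)$, with gates $+$, $\min$, $\max$ and one final threshold. It is also a polynomial-time algorithm. Theorem~\ref{thm:introcircuit} therefore follows from the next statement.

\begin{theorem}\label{thm:circuit}
Every monotone Boolean circuit for $\GAME_n$ has more than $2^{n-1}$ gates.
\end{theorem}

\subsection{The Hard Inputs}

A \emph{Max plan} $\sigma$ gives each site $u$ a pair
\[
\sigma_u=(A_u,J_u)\in\Lambda:=\{0,\dots,M-1\}\times[m].
\]
A \emph{cell} is a pair $(u,j)\in V\times[m]$. A \emph{Min plan} $\tau$ gives each cell a pair
\[
\tau_{u,j}=(B_{u,j},P_{u,j})\in\Omega:=\{0,\dots,2M-1\}\times\{0,\dots,q-1\}.
\]
We read the pointer $P_{u,j}$ as a bit position if $u$ is final, and as a site of the next layer otherwise.

Plans define weights $\omega^\sigma$ and $\omega^\tau$ by the following table. Where the stated condition fails, $\omega^\sigma_e=0$, or $\omega^\tau_e=2^{q+1}-1$, respectively.

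\begin{center}\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|l|l}
move $e$ & $\omega^\sigma_e$ & $\omega^\tau_e$\\\hline
$p_0\to(o,j)$ & $2^q-1-A_o$ \ if $j=J_o$ & $2^q-1-B_{o,j}$\\
$(u,j)\to(u,j,v)$ & $0$ & $0$\\
$(u,j,v)\to(v,j')$ & $2^q+A_u-A_v$ \ if $j=J_u$, $j'=J_v$ & $2^q+B_{u,j}-B_{v,j'}$ \ if $v=P_{u,j}$\\
$(u,j)\to(u,j,c)$ & $2^c(\lfloor A_u/2^c\rfloor+1)$ \ if $j=J_u$ & $B_{u,j}$ \ if $c=P_{u,j}$
\end{tabular}
\end{center}

\begin{lemma}\label{lem:values}
For all plans, $\GAME_n(\omega^\sigma)=1$ and $\GAME_n(\omega^\tau)=0$.
\end{lemma}

\begin{proof}
Under $\omega^\sigma$, Max enters each site $v$ with index $J_v$. If the play ends at the final site $u$, the weights before the last move telescope to $h2^q-1-A_u$. The last weight is at least $A_u+1$. Under $\omega^\tau$, Min follows the pointers, and the weights telescope to exactly $h2^q-1$.
\end{proof}

\subsection{Configurations}

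The \emph{configuration} of a pair $(\sigma,\tau)$ on a set $T\subseteq V$ lists the triples
\[
(A_u,B_u,P_u):=(A_u,B_{u,J_u},P_{u,J_u}),\qquad u\in T.
\]
We write $\delta_u=B_u-A_u$, and we say that a non-final site $u$ \emph{points to} the site $P_u$.

\begin{definition}
A configuration on $T$ is \emph{consistent} if the following hold.
\begin{enumerate}
\item[(C1)] $0\le\delta_u<M$ for all $u\in T$, and $\delta_o=0$ if $o\in T$.
\item[(C2)] No two sites of $T$ point to the same site. If $u\in T$ points to $v\in T$, then $\delta_u=\delta_v$.
\item[(C3)] If $u\in T$ is final, then $\delta_u>0$, and $P_u$ is the highest bit position where $A_u$ and $B_u$ differ.
\end{enumerate}
The \emph{trunk} is the set of sites of $T$ reached from $o$ by following pointers inside $T$. It is empty if $o\notin T$. A consistent configuration is \emph{reduced} if $\delta_u>0$ for every $u\in T$ outside the trunk.
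\end{definition}

Consistency is preserved under restriction to a subset of $T$. Each move names at most two sites, and consistency on those sites hides any conflict at the move.

\begin{lemma}\label{lem:noconflict}
Suppose the configuration of $(\sigma,\tau)$ on the sites named in a move $e$ is consistent. Then every bit that is $1$ in $\omega^\sigma_e$ is also $1$ in $\omega^\tau_e$.
\end{lemma}

\begin{proof}
We may assume that the conditions in the table hold, since otherwise $\omega^\sigma_e$ is zero or $\omega^\tau_e$ is all ones. In the first three rows the two weights are then equal, using (C1) in the first row and (C2) in the third. In the last row, (C3) gives $\lfloor A_u/2^c\rfloor+1=\lfloor B_u/2^c\rfloor$. So $\omega^\sigma_e$ is $B_u=\omega^\tau_e$ with its $c$ lowest bits cleared.
\end{proof}

\begin{lemma}[Shifting lemma]\label{lem:shift}
Take a consistent configuration on $T$, and let $C$ be the set of sites of $T$ outside the trunk that have $\delta_u=0$. Adding the same $\delta\in\{1,\dots,M-1\}$ to $B_u$ for all $u\in C$ gives a reduced configuration.
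\end{lemma}

\begin{proof}
The set $C$ contains neither the origin nor a final site, so (C1) and (C3) remain true. Let $u\in T$ point to $v\in T$. If $u$ is on the trunk, then so is $v$. If $v$ is on the trunk, then $v\ne o$, so some trunk site points to $v$, and by (C2) that site is $u$. Since also $\delta_u=\delta_v$, either both sites lie in $C$ or neither does. Hence (C2) remains true. The trunk is unchanged, and all other sites now have positive difference.
\end{proof}

\subsection{Regular Rectangles}

A nonempty set $X$ of Max plans is \emph{spread outside $T$} if
\[
\Pr_{\sigma\in X}[\sigma_U=\lambda]\le(2/|\Lambda|)^{|U|}\qquad\text{for all }U\subseteq V\setminus T\text{ and }\lambda\in\Lambda^U.
\]
A \emph{window} is a set of at most $n$ cells with distinct sites. The \emph{content} of $\tau$ in a window is its restriction to those cells. A content is \emph{heavy} for a set $Y$ of Min plans if $Y$ contains at least a $2^{-q}$ fraction of all Min plans with that content.

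\begin{definition}
A rectangle $X\times Y$ of pairs of plans is \emph{regular on $T$}, where $|T|\le n$, if
\begin{enumerate}
\item all plans in $X$ agree on $T$, and $X$ is spread outside $T$;
\item all plans in $Y$ have the same content in the window $\{(u,J_u):u\in T\}$, and this content is heavy for $Y$;
\item the common configuration on $T$ is reduced.
\end{enumerate}
\end{definition}

\begin{lemma}[Extension lemma]\label{lem:extension}
Let $X\times Y$ be regular on $T$. Assign to each $\sigma\in X$ any set $T^*(\sigma)$ of at most $2n$ sites. Then some $(\sigma,\tau)\in X\times Y$ has a consistent configuration on $T\cup T^*(\sigma)$.
\end{lemma}

\begin{proof}
We first write down, for each $\sigma$, what we need from $\tau$. We then show that a random $\tau$ almost always meets one of these demands.

\para{The demands.}
Let $\Gamma=\{0,1\}\cup\{\delta_u:u\in T\}$, so $|\Gamma|\le n+2$. Fix $\sigma\in X$ and put $T'=T\cup T^*(\sigma)$. For $v\in T'\setminus T$ define
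\[
\delta_v=\begin{cases}0&\text{if }v=o,\\ \delta_u&\text{if some }u\in T\text{ points to }v,\\ 1&\text{otherwise,}\end{cases}
\]
and set $B_v=A_v+\delta_v<2M$. The site $u$ in the second case is unique by (C2).

If $v$ is not final, let it point to a site outside $T'$ to which no other site of $T'$ points. This can be done greedily because $q>6n$.

If $v$ is final, then $\delta_v>0$. Indeed, otherwise some $u\in T$ in layer $h-1$ has $\delta_u=0$. The configuration on $T$ is reduced, so $u$ is on the trunk, and then $|T|\ge h-1>n$. We may therefore choose $P_v$ as (C3) requires.

The resulting configuration on $T'$ is consistent. Let
\[
F(\sigma)=\bigl\{\bigl((v,J_v),(B_v,P_v)\bigr):v\in T'\setminus T\bigr\}.
\]
This is a subset of $G=((V\setminus T)\times[m])\times\Omega$ with at most $2n$ elements, which concern distinct sites. It suffices to find $\sigma\in X$ and $\tau\in Y$ such that the graph of $\tau$ contains $F(\sigma)$.

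\para{A second moment bound.}
An element $((v,j),(B,P))$ can lie in $F(\sigma)$ only if $J_v=j$ and $A_v\in B-\Gamma$. Since $X$ is spread outside $T$, every $D\subseteq G$ satisfies
\begin{equation}\label{eq:spread}
\Pr_{\sigma\in X}[D\subseteq F(\sigma)]\le\Bigl(\frac{2|\Gamma|}{Mm}\Bigr)^{|D|}.
\end{equation}
(The probability is zero if two elements of $D$ concern the same site.)

Let $H\subseteq G$ contain each element independently with probability $\rho=1/((q+1)|\Omega|)$. Call a set \emph{successful} if it contains some $F(\sigma)$. Put
\[
Z=\E_{\sigma\in X}\bigl[\rho^{-|F(\sigma)|}\,\mathbf 1[F(\sigma)\subseteq H]\bigr].
\]
Then $\E Z=1$. By \eqref{eq:spread},
\[
\E Z^2=\E_{\sigma,\sigma'}\,\rho^{-|F(\sigma)\cap F(\sigma')|}
\le\E_\sigma\sum_{D\subseteq F(\sigma)}\rho^{-|D|}\Pr_{\sigma'}[D\subseteq F(\sigma')]
\le(1+\eta)^{2n},
\]
where
\[
\eta=\frac{2|\Gamma|}{Mm\rho}=\frac{4q(q+1)|\Gamma|}{m}=O\Bigl(\frac{\log^2n}{n^2}\Bigr).
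\]
So $\E Z^2\le2$, and by Cauchy--Schwarz $H$ is successful with probability at least $1/2$.

The union of $q+1$ independent copies of $H$ is unsuccessful with probability at most $2^{-q-1}$. It contains each element independently with probability at most $1/|\Omega|$. By monotonicity, the same bound on failure holds for a set $H^*$ with inclusion probability exactly $1/|\Omega|$.

\para{Passing to a plan.}
Go through the cells one at a time, and replace the values that $H^*$ offers for the cell by a single uniform value. No such step lowers the probability of success. To see this, fix everything outside the cell. Each $F(\sigma)$ uses the cell at most once. So either success is certain, or it occurs exactly when the cell offers a value from some set $E\subseteq\Omega$. Before the step this has probability $1-(1-1/|\Omega|)^{|E|}\le|E|/|\Omega|$, and afterwards it has probability $|E|/|\Omega|$.

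Hence, among the Min plans with the given content in the window, at most a $2^{-q-1}$ fraction have an unsuccessful graph. The set $Y$ contains at least a $2^{-q}$ fraction of them, so some $\tau\in Y$ is successful.
\end{proof}

The next two lemmas produce regular rectangles at the price of a few plans.

\begin{lemma}\label{lem:partition}
Every set $X$ of Max plans can be partitioned into a remainder of density at most $2^{-n}$ and a number of pieces. For each piece there is a set $T$ with $|T|\le n$ such that the plans of the piece agree on $T$ and the piece is spread outside $T$.
\end{lemma}

\begin{proof}
Repeat the following while the set $X'$ of unassigned plans has density above $2^{-n}$. Choose an inclusion-maximal $T$ for which some $\lambda$ satisfies $\Pr_{\sigma\in X'}[\sigma_T=\lambda]\ge(2/|\Lambda|)^{|T|}$. The empty set qualifies, so $T$ exists. Take $\{\sigma\in X':\sigma_T=\lambda\}$ as the next piece. It is spread outside $T$, since a violation on $U$ would let $T\cup U$ qualify. The displayed probability is at most $2^n|\Lambda|^{-|T|}$, so $|T|\le n$.
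\end{proof}

Let $C$ be a nonempty set of cells of a window. Call a content \emph{$C$-low} if its numbers $B$ on $C$ are all below $M$. A \emph{$C$-shift} adds one integer $\delta\ge1$ to all these numbers and changes nothing else.

\begin{lemma}[Cleaning lemma]\label{lem:clean}
From every set $Y$ of Min plans one can discard a set of density at most $2^{-n}$ so that each remaining $\tau$ has the following properties in every window.
\begin{enumerate}
\item The content of $\tau$ is heavy for $Y$.
\item If this content is $C$-low, then some $C$-shift of it is $C$-low and heavy for $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a window. The plans in $Y$ whose content is not heavy have density at most $2^{-q}$.

Now fix $C$ as well. Call a content \emph{extreme} if it is heavy and $C$-low, but has no heavy $C$-low shift. Divide all contents into classes of size $2M$ by adding a common constant modulo $2M$ to the numbers on $C$. Two $C$-low contents of one class have the same differences between their numbers on $C$, because these differences are congruent modulo $2M$ and have absolute value below $M$. So one of the two is a $C$-shift of the other. It follows that each class has at most one extreme content. Thus the plans with an extreme content have density at most $1/(2M)=2^{-q}$.

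There are at most $(|V|m+1)^n\le n^{8n}$ windows, and each has at most $2^n-1$ sets $C$. Discarding all the plans above costs density at most $n^{8n}2^n2^{-q}\le2^{-n}$.
\end{proof}

\subsection{The Circuit Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:circuit}]
Suppose that $g_1,\dots,g_S$ is a monotone circuit for $\GAME_n$, listed in topological order with output $g_S$, and that $S\le2^{n-1}$. Write $g_i(\sigma)$ and $g_i(\tau)$ for the values on $\omega^\sigma$ and $\omega^\tau$. A gate \emph{separates} $(\sigma,\tau)$ if it is $1$ on $\sigma$ and $0$ on $\tau$.

Let $\cX_0$ and $\cY_0$ be the sets of all Max plans and all Min plans. For $i=1,\dots,S$ put
\[
X_i=\{\sigma\in\cX_{i-1}:g_i(\sigma)=1\},\qquad Y_i=\{\tau\in\cY_{i-1}:g_i(\tau)=0\}.
\]
Apply Lemma~\ref{lem:partition} to $X_i$, and let $\cX_i$ be $\cX_{i-1}$ without the remainder. Apply Lemma~\ref{lem:clean} to $Y_i$, and let $\cY_i$ be $\cY_{i-1}$ without the discarded plans. For $\sigma\in\cX_i$, let $T_i(\sigma)$ be the set of sites attached to its piece if $g_i(\sigma)=1$, and the empty set otherwise.

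\medskip\noindent\textbf{Claim.} No pair $(\sigma,\tau)\in\cX_i\times\cY_i$ is separated by $g_i$ and has a consistent configuration on $T_i(\sigma)$.
\medskip

Take the least $i$ for which such a pair exists. Let $T=T_i(\sigma)$, and let $X$ be the piece of $X_i$ that contains $\sigma$. Consider the content of $\tau$ in the window $\{(u,J_u):u\in T\}$. It is heavy for $Y_i$.

Let $C$ be the set from Lemma~\ref{lem:shift}, with each site $u$ identified with its cell $(u,J_u)$. If $C$ is empty, the configuration is already reduced. Otherwise the content is $C$-low, since $B_u=A_u<M$ on $C$. By Lemma~\ref{lem:clean} it has a $C$-low shift that is heavy for $Y_i$, and we replace the content by this shift. The added integer is below $M$, so the new configuration is reduced by Lemma~\ref{lem:shift}.

Let $Y$ consist of the plans in $Y_i$ with the content so obtained. Then $X\times Y$ is regular on $T$, it lies in $\cX_{i-1}\times\cY_{i-1}$, and $g_i$ separates all its pairs. In particular $g_i$ is not a constant. Two cases remain.

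If $g_i$ is a bit of the weight of a move $e$, apply Lemma~\ref{lem:extension} with $T^*$ equal to the set of sites named in $e$. By Lemma~\ref{lem:noconflict}, $g_i$ does not separate the resulting pair. This is a contradiction.

If $g_i$ is the AND or the OR of $g_j$ and $g_k$, apply Lemma~\ref{lem:extension} with $T^*(\sigma')=T_j(\sigma')\cup T_k(\sigma')$. We get a pair $(\sigma',\tau')\in X\times Y$ that is consistent on both sets. Since $g_i$ separates this pair, so does one of its inputs, say $g_j$. The pair lies in $\cX_j\times\cY_j$, which contradicts the choice of $i$. The claim is proved.

\medskip
Each of $\cX_S$ and $\cY_S$ has density at least $1-S2^{-n}\ge1/2$. Hence $\cX_S\times\cY_S$ is regular on the empty set. Lemma~\ref{lem:extension}, with $T^*=T_S$, gives a pair in it that is consistent on $T_S(\sigma)$. By Lemma~\ref{lem:values} the output gate separates this pair, contrary to the claim.
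\end{proof}

\subsection{Application: Lower Bounds for Small Coefficients}\label{sec:formula}

Let $R=q+1+\lceil\log 2h\rceil$. All values of the game, and $\theta$, are below $2^R$. All binary numbers below are padded with zeros to $R$ bits.

\para{Encoding a comparison.}
We need clauses for statements of the form
\[
s\ \Rightarrow\ \epsilon_1U_1+\epsilon_2U_2+\epsilon_3U_3\ge0.
\]
Here the $U_i$ are binary numbers, the signs $\epsilon_i\in\{\pm1\}$ are not all equal, and the \emph{guard} $s$ is a variable or the constant $1$. Put $k_0=0$. Introduce carries $k_1,\dots,k_R$, each of the form $2\kappa+\kappa'-2$ with two fresh variables, so that $k_c\in\{-2,-1,0,1\}$. Consider the inequalities
\begin{equation}\label{eq:carry}
k_c+\sum_i\epsilon_iU_i(c)\ge2k_{c+1}\quad(0\le c<R),\qquad k_R+2(1-s)\ge0.
\end{equation}
Each has at most seven variables. We encode it by the clauses that exclude its falsifying assignments. If the statement is true, then \eqref{eq:carry} is satisfied by $k_c=\lfloor2^{-c}\sum_i\epsilon_i(U_i\bmod2^c)\rfloor$.

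\para{The formula.}
For each move $e$ we have $(q+1)$-bit numbers $a_e$ and $b_e$ and a variable $s_e$. For each nonterminal position $p$ we have $R$-bit numbers $\alpha_p$ and $\beta_p$. At terminal positions $\alpha_p=\beta_p=0$.

The formula $\varphi^+$ says that Max wins under the weights $a$. It consists of
\begin{itemize}
\item the clause $\bigvee_e s_e$ over the moves out of $p$, for each Max position $p$;
\item the comparison $\alpha_p\le a_e+\alpha_{p'}$ for each move $e=(p,p')$, guarded by $s_e$ if Max moves at $p$ and by $1$ otherwise;
\item the comparison $\alpha_{p_0}\ge\theta$.
\end{itemize}
The formula $\varphi^-$ says that Min wins under the weights $b$. It consists of
\begin{itemize}
\item the clause $\bigvee_e s_e$ over the moves out of $p$, for each Min position $p$;
\item the comparison $\beta_p\ge b_e+\beta_{p'}$ for each move $e=(p,p')$, guarded by $s_e$ if Min moves at $p$ and by $1$ otherwise;
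\item the comparison $\beta_{p_0}\le\theta-1$.
\end{itemize}
In both formulas, split each clause of width above three into a chain of $3$-clauses with fresh variables, in the usual way. The two formulas have disjoint sets of variables $\vx$ and $\vy$.

\begin{definition}
$\varphi_n=\varphi^+(\vx)\wedge\varphi^-(\vy)\wedge\bigwedge_{e,c}\bigl(\neg a_e(c)\vee b_e(c)\bigr)$.
\end{definition}

This is a $3$-CNF formula with $\nu=\poly(n)$ variables.

\begin{theorem}\label{thm:fixed}
If $\varphi_n$ has a semantic refutation with $S$ lines of cut width at most $W$, then $SW^3>2^{n-2}$. In particular, a refutation by integer inequalities with coefficients of absolute value at most $2^{n/4}$ has at least $2^{n/5}$ lines.
\end{theorem}

\begin{proof}
If $\GAME_n(\omega)=1$, then $\varphi^+$ is satisfiable with $a=\omega$: take $\alpha_p=\val(p)$ and let the $s_e$ select optimal moves. In the same way, if $\GAME_n(\omega)=0$, then $\varphi^-$ is satisfiable with $b=\omega$. So the circuit of Theorem~\ref{thm:interpolation} computes $\GAME_n$, and Theorem~\ref{thm:circuit} gives $2SW^3>2^{n-1}$.

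For the second statement, Lemma~\ref{lem:rank} gives $W\le\nu2^{n/4}+2$. Hence $S\ge2^{n/4}/\poly(n)\ge2^{n/5}$.
\end{proof}

\section{Lower Bounds for Arbitrary Variable Ordering}\label{sec:orders}

We now place copies of $\varphi_n$ on a common pool of variables, so that every order of the pool is bad for at least one copy. The selectors of \cite{HLT26} allow every relabelling. We allow only polynomially many, so that $\CP$ can refute the copies one by one.

\subsection{The Hard Instance}

Let $w_1,\dots,w_\nu$ be the variables of $\varphi_n$. Put $k=2\nu+1$, and choose a prime $\ell$ with $\nu k\le\ell\le2\nu k$. Fix disjoint sets $I_1,\dots,I_\nu\subseteq\mathbb F_\ell$ of size $k$. The pool consists of variables $v_t$ for $t\in\mathbb F_\ell$.

For each affine bijection $\pi$ of $\mathbb F_\ell$, call $\pi(I_i)$ the $i$-th \emph{block}. The formula $\varphi^\pi$ has two kinds of clauses.
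\begin{enumerate}
\item It has $\neg v_t\vee\neg v_{t'}$ for all distinct $t,t'$ in a common block.
\item For each clause of $\varphi_n$, it has all clauses obtained as follows. Replace each positive literal $w_i$ by $\bigvee_{t\in\pi(I_i)}v_t$. Replace each negative literal $\neg w_i$ by $\neg v_t$ for some $t\in\pi(I_i)$.
\end{enumerate}

\begin{definition}
The formula $\Psi_n$ has a selector variable $z_\pi$ for each $\pi$.Its clauses are $\bigvee_\pi z_\pi$ and $\neg z_\pi\vee K$ for every $\pi$ and every clause $K$ of $\varphi^\pi$.
\end{definition}

Each clause of $\varphi_n$ gives at most $k^3$ clauses of $\varphi^\pi$, so $\Psi_n$ has size $\poly(n)$.

\subsection{Lower Bound against OBDD Refutations for All Variable Orders}

\begin{theorem}\label{thm:allorders}
Every OBDD refutation of $\Psi_n$, in any variable order, has size at least $2^{n/5}$.
\end{theorem}

\begin{proof}
Fix the order. Let $H_0\subseteq\mathbb F_\ell$ index the first $\lfloor\ell/2\rfloor$ pool variables, and let $H_1$ index the rest. Let $H$ be either of these sets. Its density $\rho$ is at least $1/3$.

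A uniformly random $\pi$ sends two distinct points to a uniformly random pair of distinct points. So $|\pi(I_i)\cap H|$ has mean $k\rho$ and variance at most $k\rho(1-\rho)$. By Chebyshev's inequality it is zero with probability at most $(1-\rho)/(k\rho)\le2/k$. Since $2\nu/k<1$, there is a $\pi$ for which the block of every $\vx$-variable meets $H_0$ and the block of every $\vy$-variable meets $H_1$.

Set $z_\pi=1$ and all other selectors to $0$. Keep one variable from each block, in the appropriate half, and name it $w_i$. Set the other pool variables to $0$. Every clause of $\Psi_n$ becomes true or becomes a clause of $\varphi_n$. Restriction does not enlarge an OBDD. So a refutation of size $s$ becomes an OBDD refutation of $\varphi_n$ of size at most $s$ that reads $\vx$ before $\vy$. It has at most $s$ lines, each of cut width at most $s$. Theorem~\ref{thm:fixed} gives $s^4>2^{n-2}$, and the bound follows.
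\end{proof}

\section{Upper Bounds}

\subsection{A Short Refutation of the Game Formula}

The only step that needs care is a case distinction whose conclusion compares two long numbers. We carry it out one bit at a time, so that each rounding has to gain only one unit.

\begin{lemma}[Comparison lemma]\label{lem:compare}
Let $\alpha$ and $\beta$ be $R$-bit binary numbers. From the inequalities
\[
\beta-\alpha+2^{R+1}(1-s_i)\ge0\quad(i\in[d]),\qquad\sum_{i\in[d]}s_i\ge1,
\]
$\CP$ derives $\beta-\alpha\ge0$ in $\poly(R,d)$ lines, with coefficients of $O(R+\log d)$ bits.
\end{lemma}

\begin{proof}
Put $D_c=\sum_{j\ge c}2^{j-c}(\beta(j)-\alpha(j))$, so that $D_R=0$ and $D_0=\beta-\alpha$. We derive $D_c\ge0$ for $c=R-1,\dots,0$.

Assume $D_{c+1}\ge0$. Since $D_c=2D_{c+1}+\beta(c)-\alpha(c)$, the Boolean axioms give $D_c\ge-1$. They also give $2^cD_c-D_0\ge-(2^c-1)$. Add the latter to the $i$-th hypothesis and divide by $2^c$. With $K=2^{R+1-c}$ this gives
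\[
D_c+K(1-s_i)\ge0.
\]
Add $K-1$ times the inequality $D_c\ge-1$ to get $KD_c+K(1-s_i)\ge-(K-1)$. Division by $K$ gives
\[
D_c+1-s_i\ge0.
\]
Sum over $i$ and add $\sum_is_i\ge1$. The result is $dD_c\ge1-d$, and division by $d$ gives $D_c\ge0$.
\end{proof}

\begin{theorem}\label{thm:upper}
The formula $\varphi_n$ has a $\CP$ refutation of length $\poly(n)$ with coefficients of $O(n\log n)$ bits.
\end{theorem}

\begin{proof}
Adding up each chain of $3$-clauses recovers the clause that was split. Each inequality in \eqref{eq:carry} then follows from its clauses by Chv\'atal's theorem. This takes $O(1)$ lines, because only finitely many such inequalities occur up to renaming. Adding the inequalities of \eqref{eq:carry} with multipliers $2^0,\dots,2^R$ cancels the carries and gives
\[
\sum_i\epsilon_iU_i+2^{R+1}(1-s)\ge0.
\]
Adding the clauses $\neg a_e(c)\vee b_e(c)$ with multipliers $2^c$ gives $b_e-a_e\ge0$.

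We derive $\beta_p-\alpha_p\ge0$ for all positions $p$, working backwards from the terminal positions, where it is trivial. Let $e=(p,p')$ be a move. Exactly one of its two comparisons is guarded by $s_e$. Add the two comparisons, $b_e-a_e\ge0$ and $\beta_{p'}-\alpha_{p'}\ge0$. This gives
\[
\beta_p-\alpha_p+2^{R+1}(1-s_e)\ge0.
\]
We also have $\sum_es_e\ge1$ over the moves out of $p$. Lemma~\ref{lem:compare} yields $\beta_p-\alpha_p\ge0$.

At the start position, add this inequality to $\alpha_{p_0}\ge\theta$ and $\theta-1\ge\beta_{p_0}$ to obtain $0\ge1$. The game has $\poly(n)$ moves and $R=O(n\log n)$, which gives the stated bounds.
\end{proof}

Theorems~\ref{thm:fixed} and~\ref{thm:upper} prove Theorem~\ref{thm:main}.

\subsection{A Short Refutation of the Lifted Formula}

\begin{theorem}\label{thm:upperlift}
The formula $\Psi_n$ has a $\CP$ refutation of size $\poly(n)$.
\end{theorem}

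\begin{proof}
We use the following standard derivation. Let $u_1,\dots,u_d$ be variables and let $L$ be an integer linear form.
\begin{quote}
$(*)$\quad From $\sum_ju_j\le1$ and $L\ge u_j$ for all $j$, $\CP$ derives $L\ge\sum_ju_j$ in $\poly(d)$ lines.
\end{quote}
Indeed, write $\Sigma_j=u_1+\dots+u_j$. Adding $L\ge\Sigma_j$, $L\ge u_{j+1}$ and $1\ge\Sigma_{j+1}$ gives $2L-2\Sigma_{j+1}\ge-1$. Division by $2$ gives $L\ge\Sigma_{j+1}$.

Fix $\pi$ and put $W_i=\sum_{t\in\pi(I_i)}v_t$. From the clauses of the first kind we derive $W_i\le1$, adding one variable $v_t$ at a time by $(*)$ with $L=1-v_t$. The inequality $W_i\ge0$ is immediate. Next take a clause of $\varphi_n$ and its clauses of the second kind. Applying $(*)$ to one negative literal at a time derives the inequality of that clause with each $w_i$ replaced by $W_i$. The substitution $w_i\mapsto W_i$ preserves both rules of $\CP$. So Theorem~\ref{thm:upper} gives a refutation of $\varphi^\pi$ of size $\poly(n)$.

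Repeat this refutation from the clauses $\neg z_\pi\vee K$. Each line now carries an extra term $\mu(1-z_\pi)$ with an integer $\mu\ge0$. Before a division, raise $\mu$ to the next multiple of the divisor by adding copies of $1-z_\pi\ge0$. A step increases the bit length of $\mu$ by at most the bit length of its multipliers or divisor, plus one. So the size stays polynomial. The last line is $\mu(1-z_\pi)\ge1$, and we may assume $\mu\ge1$. Division gives $z_\pi\le0$. Adding these inequalities over all $\pi$ to $\sum_\pi z_\pi\ge1$ gives $0\ge1$.
\end{proof}

Theorems~\ref{thm:allorders} and~\ref{thm:upperlift} prove Theorem~\ref{thm:introobdd}.

\end{document}
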